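# Chaos for All Times in a Conservative Klein–Gordon Field on Every Circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic–quintic Klein–Gordon equation is chaotic without truncation, forcing or damping. Whenever its potential has a barrier, and for every spatial period, the flow has a compact invariant set of smooth solutions with positive topological entropy. No nonresonance condition is imposed on the equation.

## I. Introduction

Gerhardt, Frichembruder, Rizzato and Lopes [1] studied a nonlinear Klein–Gordon field at amplitudes too large for the nonlinear Schrödinger approximation. From a two-mode truncation and from simulations, they suggested that the field becomes chaotic there. They traced the strongest chaos to the local maxima of the potential. Here we prove that the full equation has chaos organized by those maxima.

With two degrees of freedom, chaos near such a saddle-center loop is well understood [2]. For a field the difficulty is the energy leakage emphasized in [1]. A chaotic subsystem drives infinitely many neutral modes, and nothing removes the energy they receive.

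Most rigorous results on chaos in partial differential equations rely on dissipation or forcing [3]. For conservative Klein–Gordon equations, the closest results give orbits homoclinic to center manifolds [4,5] and finite-time shadowing of homogeneous oscillations [6]. Giuliani, Guardia, Martin and Pasquali [7] found horseshoes in normal forms of wave and beam equations. The true solutions follow these for a finite time, and the authors identify the elliptic directions as the obstacle to persistence. We know of no published proof of positive entropy for an unforced, undamped Klein–Gordon equation on a circle.

Our method is to select itineraries whose radiation does not accumulate. A block of $n$ events has exponentially many itineraries, while the radiation at its ends is described very accurately by $O(n^{0.9})$ bits. Many blocks therefore have almost identical ends and can be joined in any order. We repeat this on longer and longer scales, losing a summable amount of entropy.

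Several ingredients are borrowed:

- the anti-integrable limit [8];
- iteration with parameter exclusion by eigenvalue variation [9,10];
- exponential conjugation [11];
- the selection of orbit segments with common ends, as in Katok's construction of horseshoes [12].

In §II we state the theorem and construct the elementary event. In §III we study chains of events and their linearization in all modes. In §IV we pass to exact solutions, and §V concludes.

## II. Model equation, homogeneous kinks, and a small wave

The equation of [1] is
$$
\partial_t^2A-\partial_x^2A+f(A)=0,\qquad f=\Phi',\qquad \Phi(A)=\frac{\omega^2A^2}{2}-\frac{A^4}{4}+\frac{A^6}{6}. \tag{1}
$$
The potential has a barrier when $0<\omega<1/2$, which includes the value $\omega=0.1$ used in [1]. Its local maxima are $\pm a$, with
$$
a^2=\tfrac12\big(1-\sqrt{1-4\omega^2}\big),\qquad m^2:=-f'(a)=2a^2(1-2a^2).
$$

**Theorem.** *Let $0<\omega<1/2$, $L>0$, and let $\kappa>0$ be small. There is a set $\Lambda$ of $L$-periodic Cauchy data, compact in $C^\infty$ and invariant under (1) for all $t\in\mathbb R$, and there are $T,\Omega>0$, with the following properties.*

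1. *Solutions in $\Lambda$ satisfy $|A|\le a+\kappa$ and have energy within $\kappa$ of $L\Phi(a)$.*
2. *The spatial mean of each solution has a bi-infinite sequence of simple zeros $t_j$, with*
$$|t_{j+1}-t_j-T-2\pi\sigma_j/\Omega|<\min(\kappa,1/\Omega),\qquad \sigma_j\in\{0,1\}.$$
3. *For each $\ell$, at least $e^{(\log2-\kappa)\ell}$ words of length $\ell$ occur in the sequences $(\sigma_j)$, and*
$$h_{\rm top}(\Lambda)\ge\frac{\log 2-\kappa}{T+2\pi/\Omega+\kappa}>0.$$

The elementary event is the homogeneous passage from $-a$ to $a$. It is the Christ–Lee kink [13], read as a function of time:
$$
K(t)=\frac{a\sinh(mt/2)}{\sqrt{\sinh^2(mt/2)+d}},\qquad d=\frac{3-6a^2}{3-4a^2}\in(0,1).
$$
Substitution gives $\dot K^2=2(\Phi(a)-\Phi(K))$. The function $W=f'(K)+m^2$ is even and decays exponentially.

Let $k$ be a large multiple of $2\pi/L$. Put $\Omega_l^2=k^2l^2-m^2$ and $\Omega=\Omega_1$. A small wave $\mathrm{Re}(Y(t)e^{ikx})$ on the kink obeys
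$$
\ddot Y+(\Omega^2+W)Y=0. \tag{2}
$$
Up to exponentially small errors at infinity, its even and odd solutions are
$$
Y_e\simeq\cos(\Omega|t|+\theta+\chi),\qquad Y_o\simeq{\rm sgn}(t)\sin(\Omega|t|+\theta-\chi).
$$
The reflection coefficient has modulus $|\sin2\chi|$. We study it by monodromy, in the spirit of [14].

**Lemma 1.** *For all large $k$, $0<|\chi|\le Ck^{-2}$.*

*Proof.* The Prüfer angle satisfies $\dot\xi=\Omega+\Omega^{-1}W\cos^2\xi$. Starting from $\xi(0)=0$ and from $\xi(0)=-\pi/2$ gives
$$
2\chi=\Omega^{-1}\int_0^\infty W\cos(2\Omega t)\,dt+O(\Omega^{-2})=O(\Omega^{-2}).
$$

Now suppose $\chi=0$. The function $W$ is rational in $e^{mt}$. It has two poles in the strip $0<{\rm Im}\,t<2\pi/m$, both on the imaginary axis. Since $\dot K^2\sim-K^6/3$ at a pole $t_*$, we have $W\sim5K^4\sim-\frac{15}{4}(t-t_*)^{-2}$. The local exponents of (2) are therefore $-3/2$ and $5/2$.

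For the exponent $-3/2$, with $c_0=1$, the Frobenius recursion is
$$j(j-4)c_j=-\Omega^2c_{j-2}+\sum_{i<j}b_{j-i}c_i,$$
where the $b_i$ do not depend on $\Omega$. Its right side at $j=4$ is $-\Omega^4/4+O(\Omega^2)\ne0$. So each local monodromy is a nontrivial Jordan block. Its only eigenline is spanned by the solution vanishing at the pole.

Because $\chi=0$, each of $Y_e\pm iY_o$ is asymptotic to a multiple of the same exponential $e^{\pm i\Omega t}$ at both ends of the real axis. Continuation by $2\pi i/m$ multiplies it by $e^{\mp2\pi\Omega/m}$ on either side of the poles. The monodromy around both poles is thus the identity.

The two local monodromies are then mutually inverse, so a nonzero solution vanishes at both poles. On the segment $t=is$ joining them, (2) reads $Y_{ss}=(\Omega^2+W(is))Y$. There $W(is)$ is real and bounded below. For large $\Omega$ this contradicts the maximum principle. ∎

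We next join successive events. Take
$$
Y=c_eY_e+ic_oY_o,\qquad c_{e,o}=\tfrac12(\cos\beta\pm\sin\beta).
$$
Then $Y(-t)=\overline{Y(t)}$, and $2Y\simeq pe^{i(\Omega t+\theta)}+qe^{-i(\Omega t+\theta)}$ as $t\to+\infty$, where
$$
p=\cos\beta\cos\chi+i\sin\beta\sin\chi,\qquad q=\sin\beta\cos\chi-i\cos\beta\sin\chi .
$$
The outgoing part of $Y(t)$ equals the incoming part of $e^{i\varphi}Y(t-T)$ when
$$
\varphi=\arg p+\arg q,\qquad \Omega T=\arg q-\arg p-2\theta\pmod{2\pi}. \tag{3}
$$
The freedom to add $2\pi/\Omega$ to $T$ provides the two symbols.

At $\beta=0$ we have $(\arg p)'=\tan\chi$ and $(\arg q)'=\cot\chi$. By Lemma 1, $dT/d\beta\neq0$ and
$$
(d\varphi/dT)^2=\Omega^2/\cos^22\chi=k^2-m^2+O(k^{-2})<k^2-m^2/4=(\Omega_2/2)^2
$$
for large $k$. Fix such a $k$, and a small $\beta_0>0$ at which these properties persist.

Choose a large $H$ such that $T=3H$ solves (3) at $\beta_0$. We use $\lambda=T-3H$ as parameter. The functions $\beta(\lambda)$ and $\varphi(\lambda)$ are holomorphic on a disc $D_0$ independent of $H$. Shrinking $D_0$, we have for real $\lambda$
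$$
c_e>c_o>0,\qquad |\varphi'(\lambda)|\le(1-c)\,\Omega_l/l<k\quad(l\ge2). \tag{4}
$$
The parameter $\lambda$ belongs to the solution rather than to the equation. This is why no value of $L$ or $\omega$ will be excluded.

Below, $c,C>0$ are independent of $H$, of the word and of its length. When $C$ is an exponent, it is an absolute constant.

## III. Beyond the two-mode approximation

### The action of a chain

Let $n$ be even and $\sigma\in\{0,1\}^n$. We work on the torus $y\in\mathbb R/2\pi\mathbb Z$, $s\in\mathbb R/3Hn\mathbb Z$, and write $\langle\cdot\rangle$ for the $y$-average. Put $s_j=3Hj$. We call $[s_j-H,s_j+H]$ a *window*, $[s_j+H,s_j+2H]$ a *gap*, and $[s_j,s_{j+1}]$ a *cell*.

Physical coordinates are defined by $dt=\alpha\,ds$ and $y=kx+\int\gamma\,ds$, so that $\partial_t$ becomes
$$
\mathcal D=\alpha^{-1}(\partial_s+\gamma\partial_y).
$$
In the windows, $\alpha=\alpha_*:=T/3H$ and $\gamma=\gamma_*:=\varphi/3H$. In the $j$th gap they are unknown constants $\alpha_j,\gamma_j$.

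Let $\mathcal K(s)=(-1)^jK(\alpha_*(s-s_j))$ in the $j$th window. Cut it off smoothly to its limiting value in the outermost unit intervals, and extend it by $\pm a$ across the gaps. We write the field as $u=\mathcal K+rU$, with $r$ small.

The unknown $z=(U,(\alpha_j),(\gamma_j))$ lies in the Hilbert space $X\subset H^1\times\mathbb R^{2n}$ defined by
$$
\langle U(s_j)\rangle=\langle U(s_j)\sin y\rangle=0\quad\text{for all }j.
$$
Let $\Pi_N$ project onto the $y$-modes $|l|\le N$, and let $X_N$ be the subspace where $U=\Pi_NU$. We also use the local norm
$$
|z|_*=\sup|U|+\sup_j\big(\|U\|_{H^1(\text{cell }j)}+|\alpha_j|+|\gamma_j|\big).
$$

The free wave of §II has energy density $e=\Omega^2/8$ and momentum $\varpi=\frac12{\rm Im}(\bar Y\dot Y)$. The action at fixed energy and momentum is
$$
\mathcal A=\int\Big[\frac{\alpha}{r^2}\Big\langle\tfrac12(\mathcal Du)^2-\tfrac12k^2u_y^2-\Phi(u)+\Phi(a)\Big\rangle+\alpha e-\gamma\varpi\Big]ds .
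$$
We denote its gradient in $X$ by $\mathcal F$.

The reference chain $z^0_\sigma$ has $\alpha_j=\alpha_*+2\pi\sigma_j/(\Omega H)$ and $\gamma_j=\gamma_*$. In the $j$th window,
$$
U^0={\rm Re}\big[Y(\alpha_*(s-s_j))\,e^{i(y-\gamma_*(s-s_j))}\big],
$$
with $Y$ cut off to its asymptotic form at the ends. In the gaps $U^0$ continues as a free wave. The pieces match by (3).

Expanding in $r$ shows that $\mathcal A$ is a constant plus
$$
\mathcal A_0=\int\Big[\frac\alpha2\big\langle(\mathcal DU)^2-k^2U_y^2-f'(\mathcal K)U^2\big\rangle+\alpha e-\gamma\varpi\Big]ds
$$
plus two remainders. The first is linear in $U$, supported in the windows, with coefficient $O(e^{-cH}/r)$. The second is a polynomial in $U$ with coefficients $O(r)$. Hence, uniformly for $\lambda\in D_0$,
$$
\|\mathcal F(z^0_\sigma)\|\le (nH)^C\,(r+e^{-cH}/r). \tag{5}
$$

**Lemma 2.** *For real $\lambda$, a critical point of $\mathcal A$ on $X_N$ that is close to $z_\sigma^0$ in $|\cdot|_*$ solves*
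$$
\mathcal D^2u-k^2u_{yy}+\Pi_Nf(u)=0. \tag{6}
$$

*Proof.* Varying $U$ gives (6), except that $\mathcal Du$ may jump at $s_j$ by $\mu_0+\mu_1\sin y$. Energy and momentum are conserved within each cell. Varying $\alpha_j$ and $\gamma_j$ shows that they equal $\Phi(a)+r^2e$ and $r^2\varpi$ in every cell.

The jump of the momentum $\langle u_y\mathcal Du\rangle$ is $-\mu_1\langle u\cos y\rangle$. Since $Y(0)\neq0$, this forces $\mu_1=0$. Equality of the energies then says that the two one-sided values of $\langle\mathcal Du\rangle$ have equal squares. Both are $(-1)^j\dot K(0)+O(r)$, by the mean of (6) and $u=\mathcal K+O(r)$. Hence $\mu_0=0$. ∎

### The linearized chain

Let $\mathcal H_0(\lambda)$ be the Hessian of $\mathcal A_0$ at $z^0_\sigma(\lambda)$, viewed as a bounded self-adjoint operator on $X$. From now on, a prime on an operator or quadratic form is the total derivative in $\lambda$. The next estimate says that small eigenvalues all move in one direction.

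**Lemma 3.** *For large $H$ and real $\lambda\in D_0$,*
$$
(\mathcal H_0'z,z)\le-\frac cH\|z\|^2+H^C\|\mathcal H_0z\|^2. \tag{7}
$$

*Proof.* The operator splits into blocks: mode $0$; modes $\pm1$ together with the gap variables; and modes $\pm l$ for each $l\ge2$. Since $\|\mathcal H_0'\|\le H^C$, on the first two blocks it suffices to prove $\|z\|\le H^C\|\mathcal H_0z\|$.

*Mode 0.* In physical time the form is $\int(\dot w^2-f'(\mathcal K)w^2)dt$, with $w=0$ at the kink centers. On the line, $-\partial_t^2-f'(K)$ has the positive even ground state $\dot K$ at eigenvalue $0$, and essential spectrum $[m^2,\infty)$. Its Dirichlet restriction to a half-line is therefore at least $c>0$. A partition of unity in each gap costs $O(H^{-2})$, so the block is uniformly positive.

*Sources.* On a fixed mode, $\mathcal H_0z=v$ is a first-order system for the amplitude and its momentum. After absorbing $v_s$ into the momentum, its forcing is in $L^2$ and is controlled locally by $v$. On a bounded number of cells, Duhamel's formula gives a particular solution bounded by $H^C$ times the local norm of $v$. The squares of these local norms sum to at most $C\|v\|^2$.

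*Modes $\pm1$.* First suppose that $v$ vanishes on a window and its two adjacent gaps.

In a gap, the variations of energy and momentum are constant, because both are conserved for every $\alpha_j,\gamma_j$. The two gap equations say that these variations vanish. As in Lemma 2, the momentum balance removes the possible jump at $s_j$.

The variation in the window is therefore $\delta c_eY_e+i\,\delta c_oY_o$, and the constraint makes $\delta c_e$ real. For complex coefficients, the energies on the two sides and the momentum are fixed nonzero multiples of
$$
|c_e|^2+|c_o|^2\pm2\sin2\chi\;{\rm Im}(\bar c_ec_o),\qquad \cos2\chi\;{\rm Re}(\bar c_ec_o).
$$
Since $\sin2\chi$ and $\cos2\chi$ are nonzero, the vanishing of their variations gives
$$
{\rm Im}\,\delta c_o=0,\qquad c_e\delta c_e+c_o\delta c_o=0,\qquad c_o\delta c_e+c_e\delta c_o=0 .
$$
This system is invertible by (4). The $O(e^{-cH})$ cutoff errors do not affect its invertibility. So the variation vanishes in the window.

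In a gap the wave has two components, of nonzero amplitudes $|p|/2$ and $|q|/2$. The gap variables advance their phases by $H(\pm\Omega\,\delta\alpha_j-\delta\gamma_j)$. Thus the variations at the two ends of the gap determine $\delta\alpha_j$ and $\delta\gamma_j$.

For general $v$, the same linear systems have right sides bounded by $H^C$ times the local norm of $v$. They bound $z$ on each cell in terms of $v$ on neighboring cells. Summing squares gives the claim.

*Modes $\pm l$, $l\ge2$.* Up to a constant factor the form is
$$
Q(w)=\int\alpha\big(|\mathcal Dw|^2-(\Omega_l^2+\mathcal W)|w|^2\big)ds,\qquad \mathcal W=f'(\mathcal K)+m^2 .
$$
In windows and gaps alike, $\alpha'=1/3H$ and $\gamma'=\varphi'/3H$. Hence
$$
Q'=-\frac1{3H}\int\Big(|\mathcal Dw|^2+\Omega_l^2|w|^2-2\varphi' l\,{\rm Re}(iw\overline{\mathcal Dw})\Big)ds-\int\partial_\lambda(\alpha\mathcal W)|w|^2ds .
$$
By (4),
$$
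Q'\le-\frac cH\|w\|^2+\frac CH\int g\,|w|^2ds,\qquad g(s)=\exp\big(-c\min_j|s-s_j|\big).
$$
The last integral is at most $Cl^{-2}\|w\|^2$. This proves (7) for $l\ge l_0$, with $l_0$ independent of $H$.

For $l<l_0$, the energy of a homogeneous solution changes by a bounded factor across a cell, because $\int_{\rm cell}|\mathcal W|\le C$. Subtracting a particular solution in each cell gives
$$
\int g|w|^2ds\le CH^{-1}\|w\|^2+H^C\|\mathcal H_0w\|^2 .
$$
This proves (7) for large $H$. ∎

## IV. Full spatiotemporal dynamics

We construct chains of lengths $n_1,n_2=n_1^R,n_3=n_2^R,\dots$, where $R\ge1000$ is a large absolute integer. We choose $R$ first and then $H$. At length $n$ set
$$
B=n^{0.001},\quad M=n^{0.7},\quad N=\lfloor n^{0.75}\rfloor,\quad \eta=n^{-2.6},\quad \varepsilon=e^{-n^{0.03/R}},\quad \delta=e^{-n^{0.04}} .
$$
Write $\Box=\mathcal D^2-k^2\partial_y^2$. "Degree" means degree as a trigonometric polynomial in $y$.

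A *stage of length $n$* consists of a set of words $\mathcal V\subset\{0,1\}^n$, a disc $D\subset D_0$ with real center and radius $\rho\ge1/B$, and approximate solutions $\tilde z_\sigma(\lambda)$ for $\sigma\in\mathcal V$. These are holomorphic on $D$, real for real $\lambda$, and satisfy:

- **(a)** $\tilde U$ has degree at most $B$, and $|\mathcal D\tilde U|\le B$.
- **(b)** $|\tilde z_\sigma-z^0_\sigma|_*+|\partial_\lambda(\tilde z_\sigma-z^0_\sigma)|_*\le\Delta$, where $\Delta$ is the sum of $\varepsilon^{1/2}$ over the earlier stages.
- **(c)** $\|\mathcal F(\tilde z_\sigma)\|\le\varepsilon$.
- **(d)** Let $I$ be the real interval of length $\rho$ concentric with $D$, and let $V=f'(\mathcal K+r\tilde U)$. For $\lambda$ in a subset of $I$ of measure at least $3\rho/4$, and for each $\sigma$, there is a real function $\psi$ on the torus, of degree at most $4B$, with
$$|\Box\psi-V_y|\le\varepsilon,\qquad |\mathcal D^i\psi|\le B\quad(0\le i\le3).$$

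To start, take an even $n_1\in[H^R,H^R+2)$ and put $r=\varepsilon_1^2$. Use all words, with $D=D_0$, $\tilde z_\sigma=z_\sigma^0$ and $\psi=0$. By (5) this is a stage. Note that $r$ and $\Delta\le2\varepsilon_1^{1/2}$ are smaller than any fixed negative power of $H$.

**Proposition.** *A stage of length $n$ yields a stage of length $n^+=n^R$ on a disc $D^+\Subset D$. Its words are all the concatenations of words from a set $\mathcal C\subset\mathcal V$ with*
$$
\#\mathcal C\ge\tfrac12e^{-n^{0.9}}\,\#\mathcal V. \tag{8}
$$
*For $\sigma\in\mathcal C$ and real $\lambda\in D^+$, there is a solution $z_\sigma$ of (6) with $|z_\sigma-\tilde z_\sigma|_*\le\varepsilon^{1/2}$.*

The proof has five steps.

### 1. Choosing the parameter

Let $\mathcal H(\lambda)$ be the Hessian of $\mathcal A|_{X_N}$ at $\tilde z_\sigma(\lambda)$. Its entries are multiplication operators in the quadratic form, or integrals over single gaps. So (b) gives
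$$
\|\mathcal H-\mathcal H_0\|+\|\mathcal H'-\mathcal H_0'\|\le H^C(r+\Delta),
$$
uniformly in $n$ and $N$. By (7), a unit eigenvector with eigenvalue of modulus at most $H^{-C}$ satisfies $(\mathcal H'z,z)\le-c/H$.

The form $\mathcal H$ is uniformly positive on vectors with no gap component and no $s$-frequency below $CN$. These form a subspace of codimension at most $CHnN^2$. Hence the spectrum below a fixed positive number consists of at most that many eigenvalues.

The ordered eigenvalues are Lipschitz in $\lambda$. Almost everywhere their derivatives equal $(\mathcal H'z,z)$ for a unit eigenvector $z$ [15]. Each therefore crosses $[-\eta,\eta]$ at most once, over a parameter interval of length at most $CH\eta$. Thus
$$
\|\mathcal H(\lambda)^{-1}\|\le\eta^{-1} \tag{9}
$$
outside a subset of $I$ of measure at most $CH^2nN^2\eta\le CH^2n^{-0.1}\le\rho/8$.

Averaging over words, we find a value $\lambda_0$ allowed by (d) at which (9) holds for at least half of $\mathcal V$. We keep those words.

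### 2. Confining the radiation

Let $G=e^{|\partial_y|/M}$, and let $\|z\|_M$ be the norm of $z$ after $U$ is replaced by $GU$. We claim that at $\lambda_0$
$$
\|\mathcal H^{-1}F\|_M\le n^C\|F\|_M. \tag{10}
$$
It is essential that $M\ll n$. Condition (d) is what makes this possible.

Write $|\cdot|_j$ for the $H^j$ norm on the torus, and $\Xi$ for any quantity bounded by $n^C\|F\|_M$. Put $\mathcal L=\Box+V$.

The coefficients of $\mathcal H$ have degree at most $5B\ll M$. So modes above $M/2$ couple neither to the gap variables nor to the constraints. For $g$ with modes in $3M/4\le|l|\le N$, (9) gives
$$
|g|_1\le C\eta^{-1}|\Pi_N\mathcal Lg|_{-1}. \tag{11}
$$
Here duality is taken with the measure $\alpha\,ds\,dy$.

Let $w$ be the field component of $z=\mathcal H^{-1}F$. Let $P$ project onto $M\le|l|\le N$, and put $v=GPw$. By (9), $\|z\|\le\Xi$. Hence the modes of $v$ below $2M$ have norm at most $\Xi$, and
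$$
\Box v+PGVG^{-1}v=h,\qquad |h|_{-1}\le\Xi. \tag{12}
$$
After subtracting $(\mathcal D^2-1)^{-1}h$ from $v$, we may assume $|h|_1\le\Xi$. It remains to show $|v|_1\le\Xi$.

Put $\mathcal S=\partial_y^{-1}|\partial_y|$. Expanding $e^{(|l|-|l'|)/M}$ for $|l-l'|\le4B$ gives
$$
GVG^{-1}v=Vv+M^{-1}V_y\mathcal Sv+Ev,\qquad |Ev|_0\le B^{10}M^{-3}|v|_1 .
$$
We remove the first-order term using $\psi$. For $\mathcal Y=(\mathcal D\psi)\mathcal D+k^2\psi_y\partial_y$, direct calculation gives
$$
[\Box,\mathcal Y]=2(\mathcal D^2\psi)\Box+2k^2(\Box\psi)\partial_y^2+\mathcal Z,\qquad \mathcal Z=(\mathcal D\Box\psi)\mathcal D+k^2(\Box\psi)_y\partial_y .
$$
Set $\mathcal Q=(2k^2M)^{-1}\mathcal Y\mathcal S\partial_y^{-2}$ and $g=v+\Pi_N\mathcal Qv$. Then
$$
\begin{aligned}
\Pi_N\mathcal Lg={}&h+(\Pi_N-P)\big(Vv+M^{-1}V_y\mathcal Sv\big)\\
&-PEv+M^{-1}\Pi_N(\Box\psi-V_y)\mathcal Sv+\Pi_NV\Pi_N\mathcal Qv\\
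&+(2k^2M)^{-1}\Pi_N\big[(\mathcal Y+2\mathcal D^2\psi)\mathcal S\partial_y^{-2}\Box v+\mathcal Z\mathcal S\partial_y^{-2}v\big].
\end{aligned}
$$
Apart from $h$, the first line involves only modes of $v$ below $2M$. It is therefore bounded by $\Xi$.

By (12) and (a), $|\Box v|_1\le\Xi+CB^2|v|_1$. The last two lines thus have $L^2$ norm at most $\Xi+CB^{10}M^{-3}|v|_1$. Their modes exceed $M/2$, so the $H^{-1}$ norm gains another factor $C/M$.

Using $\mathcal D^2v=\Box v+k^2v_{yy}$, we also have $|\mathcal Qv|_1\le\Xi+B^{10}M^{-2}|v|_1$. Now (11) gives
$$
|v|_1\le\Xi+C\eta^{-1}B^{10}M^{-4}|v|_1=\Xi+Cn^{-0.19}|v|_1 .
$$
This proves (10).

### 3. Solving the truncated equation

On $X_N$ we have
$$\sup_s\sum_le^{|l|/M}|\hat U_l(s)|\le n^C\|z\|_M,$$
and the left side is an algebra norm. So the first two $z$-derivatives of the projected gradient are bounded by $n^C$ in $\|\cdot\|_M$ near $\tilde z_\sigma$. Cauchy's estimate gives $\|\mathcal H(\lambda)-\mathcal H(\lambda_0)\|_M\le n^C|\lambda-\lambda_0|$ near $\lambda_0$. The residual in (c) has degree at most $5B$, so its weighted norm is at most $3\varepsilon$.

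Let $\rho^+=n^{-C_1}$, with $C_1$ a large absolute constant. For $|\lambda-\lambda_0|\le4\rho^+$, the map
$$
\zeta\mapsto\zeta-\mathcal H(\lambda_0)^{-1}\Pi_N\mathcal F(\tilde z_\sigma(\lambda)+\zeta)
$$
is a contraction of the ball $\|\zeta\|_M\le\varepsilon^{2/3}$ in $X_N$. Here $\Pi_N$ leaves the gap components unchanged.

Its fixed point gives a critical point $z_\sigma=\tilde z_\sigma+\zeta$, holomorphic in $\lambda$ and real for real $\lambda$. By Lemma 2 and analytic continuation, $z_\sigma$ solves (6).

The residual of $z_\sigma$ in the full space $X$ is represented by the function $-\alpha r^{-1}(1-\Pi_N)f(u)$. By the weighted bound, its size is at most
$$
n^Ce^{-N/M}\le\delta. \tag{13}
$$

### 4. Selecting and joining blocks

For each retained word define $\Theta^\pm=\int(\pm k\alpha-\gamma)\,ds$. With $V$ now evaluated at $z_\sigma$, consider
$$
\partial_s\xi_l^\pm=il(\pm k\alpha-\gamma)\xi^\pm_l+il\alpha\hat V_l,\qquad 1\le l\le4N. \tag{14}
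$$
Across the whole block this acts as $\xi\mapsto e^{il\Theta^\pm}\xi+J_l^\pm$.

We classify words by the following functions of $\lambda$:
$$
\hat U_l(0),\quad \mathcal D\hat U_l(0)\quad(|l|\le N);\qquad \Theta^\pm;\qquad J_l^\pm\quad(1\le l\le4N).
$$
There are $O(N)$ of them. They are holomorphic and bounded by $n^C$ on $|\lambda-\lambda_0|<4\rho^+$. For $J_l^\pm$ this uses $Nn\rho^+\ll1$.

On the disc of half that radius, each function is determined within $\delta$ by $O(\log\delta^{-1})$ normalized Taylor coefficients, each rounded to precision $\delta^2$. The number of classes is therefore at most
$$
\exp\big(CN\log^2\delta^{-1}\big)\le\exp(Cn^{0.83})\le\exp(n^{0.9}).
$$
Let $\mathcal C$ be a largest class. It satisfies (8), and its members have data agreeing within $2\delta$.

Let $D^+$ be the disc of center $\lambda_0$ and radius $\rho^+$. Concatenate any $n^+/n$ solutions with words in $\mathcal C$. At each junction, remove the jump of $U$ by adding that jump times a cutoff on the following unit interval. This preserves the constraints.

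The residual of the result has three parts: the tails (13), the cutoff errors, and the jumps of $\mathcal DU$ regarded as elements of $H^{-1}$. Its norm is at most
$$
(n^+)^C\delta\le e^{-n^{0.03}}=\varepsilon^+ .
$$
This is (c) for the new stage.

Property (b) follows from Cauchy's estimate for $\zeta$ and for the junction corrections, since reference chains concatenate exactly. Equation (6) gives $|\mathcal DU|\le n^C$. Hence (a) and $\rho^+\ge1/B^+$ hold once $B^+=n^{R/1000}$ exceeds the relevant powers $n^C$. These exponents do not depend on $R$, so such an $R$ exists.

### 5. Recovering property (d)

Fix one word of $\mathcal C$. Each cell contributes $\pm k-\varphi'+O(H\varepsilon_1^{1/2})$ to $\partial_\lambda\Theta^\pm$. By (4), this derivative has constant sign and modulus between $cn$ and $Cn$.

Consequently
$$
|e^{il\Theta^\pm}-1|\ge\rho^+/n\qquad(1\le l\le4N)
$$
outside a subset of the new interval of measure at most $CN\rho^+/n\le\rho^+/4$. For the remaining $\lambda$, the affine maps of this word have fixed points of size at most $n^C$.

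Start (14) at these fixed points and integrate along any concatenation. The linear parts have modulus one, and the block maps agree within $n^C\delta$ at these points. So errors only add. The solution stays bounded by $n^C$ and returns within $(n^+)^C\delta$ of its initial value.

Put $\hat\psi_l=(\xi_l^+-\xi_l^-)/(2ikl)$, $\hat\psi_{-l}=\overline{\hat\psi_l}$ and $\hat\psi_0=0$. Then $\xi_l^\pm=(\mathcal D\pm ikl)\hat\psi_l$ and $\Box\psi=V_y$.

To make $\psi$ periodic, take the solution of $\Box\psi_0=0$ whose final data equal the mismatch, and subtract it with a cutoff on the last unit interval. This changes $\Box\psi$ by at most $(n^+)^C\delta\le\varepsilon^+$. The equation gives $|\mathcal D^i\psi|\le n^C\le B^+$ for $i\le3$. This proves (d), and the Proposition. ∎

### Passage to the limit

The nested discs have a common real point $\lambda_\infty$. We fix this value and put $T=3H+\lambda_\infty$. Let $\mathcal C_i$ be the class selected at stage $i$. By (8),
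$$
\frac{\log\#\mathcal C_i}{n_i}\ge\log2-2\sum_{j\ge1}n_j^{-0.1}\ge\log2-\kappa \tag{15}
$$
for large $H$.

Each stage changes $U$ by a function of degree at most $N$ and size at most $\varepsilon^{1/2}$. For every $b$, the series $\sum_iN_i^b\varepsilon_i^{1/2}$ converges. So all spatial derivatives of the solutions $z_\sigma$ are bounded uniformly in time, word and stage. By (6), so are all their derivatives in the physical variables $(x,t)$. In these variables they are defined for all times and have spatial period $2\pi/k$, which divides $L$.

Consider all $C^\infty_{\rm loc}$ limits, as $i\to\infty$, of space-time translates of the solutions with words in $\mathcal C_i$. Let $\Lambda$ be the set of their Cauchy data. By the Arzelà–Ascoli theorem and a diagonal argument, $\Lambda$ is nonempty, compact in $C^\infty$, and invariant. Since $N_i\to\infty$, the limits solve (1).

Their energy is $L(\Phi(a)+r^2e)$, and $|A|\le a+Cr$. This gives assertion 1.

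The mean of each solution stays within $Cr$ of its chain $\mathcal K$, in $C^1$. It vanishes exactly at the kink centers, with slope close to $\pm\dot K(0)$. By (b), the waiting times are $T+2\pi\sigma_j/\Omega+O(H\varepsilon_1^{1/2})$. This gives assertion 2.

Let $\mathcal E_\ell$ be the set of words of length $\ell$ that occur inside words of $\mathcal C_i$ for infinitely many $i$. By compactness, each is realized in $\Lambda$. For large $i$, every subword of length $\ell$ of a word of $\mathcal C_i$ lies in $\mathcal E_\ell$. Hence
$$
\#\mathcal C_i\le2^\ell(\#\mathcal E_\ell)^{n_i/\ell}.
$$
With (15), this gives $\#\mathcal E_\ell\ge e^{(\log2-\kappa)\ell}$.

For each word in $\mathcal E_\ell$, choose a solution that begins this word at a zero at $t=0$. Suppose two such solutions have means closer than a small fixed number on $[0,\ell(T+2\pi/\Omega+\kappa)+1]$. Their zeros are uniformly transverse, so they pair off within a time much smaller than $1/\Omega$. The two words then coincide.

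The chosen solutions thus form a separated set, at a resolution independent of $\ell$. Letting $\ell\to\infty$ gives assertion 3 and completes the proof of the Theorem. ∎

## V. Final conclusions

The barrier chaos suggested in [1] exists in the untruncated conservative field and lasts for all time. It occurs for every $0<\omega<1/2$ and on every circle, at amplitude close to $a$. For $\omega=0.1$ this means $A/\omega\approx1$. On the set $\Lambda$ every Sobolev norm stays bounded, so chaos does not by itself force a cascade of energy to ever higher modes.

The solutions can also be viewed on the whole line. The separation argument uses only their spatial mean, so translation in any space-time direction with a nonzero time component has positive entropy. After a Lorentz boost, both coordinate axes are such directions. Equation (1) therefore has a compact family of smooth solutions on which both time evolution and spatial translation have positive entropy.

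Nonintegrability enters through Lemma 1. The sine-Gordon kink is reflectionless, and the construction fails for that equation at this point.

The theorem does not locate the lower numerical threshold reported in [1]. It also does not assert that chaos is typical, or that the entropy grows in proportion to the length of the system.

## References

[1] G. J. L. Gerhardt, M. Frichembruder, F. B. Rizzato and S. R. Lopes, *Breakdown of modulational approximations in nonlinear wave interaction*, arXiv:chao-dyn/9905040.

[2] L. M. Lerman, Selecta Math. Soviet. **10**, 297 (1991); A. Mielke, P. Holmes and O. O'Reilly, J. Dynam. Differential Equations **4**, 95 (1992); C. Grotta Ragazzo, Commun. Math. Phys. **166**, 255 (1994).

[3] P. Holmes and J. Marsden, Arch. Rational Mech. Anal. **76**, 135 (1981); M. Berti and C. Carminati, Nonlinear Anal. **48**, 481 (2002); Y. C. Li, *Chaos in partial differential equations*, arXiv:0909.0910.

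[4] J. Shatah and C. Zeng, Nonlinearity **16**, 591 (2003).

[5] B. Grébert, T. Jézéquel and L. Thomann, arXiv:1211.4155.

[6] B. Grébert, T. Jézéquel and L. Thomann, arXiv:1312.1851.

[7] F. Giuliani, M. Guardia, P. Martin and S. Pasquali, *Chaotic-like transfers of energy in Hamiltonian PDEs*, arXiv:2006.09309.

[8] S. Aubry and G. Abramovici, Physica D **43**, 199 (1990).

[9] W. Craig and C. E. Wayne, Comm. Pure Appl. Math. **46**, 1409 (1993); M. Berti and P. Bolle, Nonlinearity **25**, 2579 (2012).

[10] F. Wegner, Z. Phys. B **44**, 9 (1981).

[11] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

[12] A. Katok, Publ. Math. IHÉS **51**, 137 (1980).

[13] N. H. Christ and T. D. Lee, Phys. Rev. D **12**, 1606 (1975).

[14] J. J. Morales-Ruiz and J. M. Peris, Ann. Fac. Sci. Toulouse Math. **8**, 125 (1999).

[15] T. Kato, *Perturbation Theory for Linear Operators*, Chapter VII (Springer, 1966).
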